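\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{ThNum}{Theorem}
\newtheorem{LemNum}{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}

\newcommand{\hyp}{\mathbf H}
\newcommand{\ball}{\mathbf B}
\newcommand{\complex}{\mathbf C}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Mo}{M^{\circ}}
\newcommand{\Uo}{U^{\circ}}

\begin{document}

\title[Rigidity of complex hyperbolic cone-manifolds]{Cone angles and global rigidity of complex hyperbolic cone-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston's spaces of weighted points on the sphere are complex hyperbolic cone-manifolds, whose holonomy is usually not discrete. We ask whether a closed cone-manifold of this kind, of complex dimension at least two, is determined by its topological type and its cone angles. We show that its holonomy is so determined whenever the angles are less than $2\pi$, however complicated the singular set is, and that the volume strictly decreases when the angles increase. If the topological type is that of a compact ball quotient orbifold, then cone angles of arbitrary size determine the cone-manifold up to isometry.
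\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed complex hyperbolic cone-manifold of complex dimension $n$, and $\Sigma$ its singular set. The regular part $\Mo=M-\Sigma$ is locally modelled on the unit ball $\ball\subset\complex^n$, and so it has a developing map and a holonomy representation,
\begin{equation*}
 \dev_M:\widetilde{\Mo}\to\ball,\qquad \rho_M:\pi_1(\Mo)\to\PU(n,1).
\end{equation*}
The strata of complex codimension one will be called \emph{divisors}. Each of them carries a cone angle. We say that $M$ and $M'$ have the \emph{same type} if there is a bi-Lipschitz homeomorphism $h:M\to M'$ which carries strata onto strata. It is not required to respect complex structures or orientations. We always take $n\geq 2$, since cone points on a surface can be moved.

The global rigidity problem asks whether the type and the cone angles determine $M$. Two features separate it from Mostow's theorem. The holonomy need not be discrete, so that there is no boundary map to work with. Also $\Sigma$ may have many branches through a point, and the complex structure is a part of the unknown.

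The basic examples are the spaces of weighted points on the complex projective line, studied by Deligne and Mostow \cite{DM} and by Thurston \cite{Thurston}. Kojima, Nishi and Yamashita \cite{KNY} took their real slices. For five and six points, they showed that a small change of weights is detected by the deformation theory of real hyperbolic structures.

For real hyperbolic $3$-cone-manifolds singular along links, Hodgson and Kerckhoff \cite{HK} proved local rigidity for cone angles at most $2\pi$. Kojima \cite{Kojima} proved global rigidity for angles at most $\pi$, and Weiss \cite{Weiss} extended it to singular graphs. Global rigidity fails above $2\pi$ by examples of Izmestiev \cite{Izmestiev}. Between $\pi$ and $2\pi$ it is open, see K.~Yoshida \cite{Yoshida}, although the parallel question for convex polyhedra was recently answered by Li and Xiang \cite{LiXiang}. We do not settle this real problem. We treat its counterpart in the complex geometry from which the configuration spaces come.

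Our first aim is to make the harmonic map method of Siu \cite{Siu} work on a cone-manifold with arbitrary strata and arbitrary angles. We show in Theorem 1 that an equivariant Lipschitz map of nonzero volume can be moved a bounded distance to a holomorphic or antiholomorphic map.

Our second aim is to derive rigidity. When the cone angles are less than $2\pi$, we show in Theorem 2 that they determine the holonomy, and that the volume is strictly decreasing in them. No condition is put on the type. When the type is that of a compact orbifold $\Lambda\backslash\ball$, we show in Theorem 3 that the cone angles determine $M$ up to isometry. Here the angles may be of any size, in contrast with the real case. For a general type we identify only the holonomy, and we do not prove that the two cone-manifolds are isometric.

The Bochner formula we use is due to Siu \cite{Siu} and Sampson \cite{Sampson}, and its algebraic consequences to them and to Carlson and Toledo \cite{CT}. Pluriharmonic maps on quasi-projective varieties are constructed by Mochizuki \cite{Mochizuki} and by Daskalopoulos and Mese \cite{DaskMese}. We assume no algebraic structure, and work in the cone metric itself. Uniqueness of K\"ahler--Einstein cone metrics on a fixed complex manifold goes back to Jeffres \cite{Jeffres}.

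Section 2 constructs the holomorphic map, and Section 3 applies it to a pair of cone-manifolds.

\section{Straightening}

\subsection{Cone charts on $M$}

We use cone-manifolds as in \cite{Thurston, McMullen}, and include in the definition that the strata are complex. Thus $M$ is compact and connected, and is divided into finitely many connected strata. A point $x$ of a stratum of complex codimension $c$ has a neighborhood, called a \emph{chart}, of the form
\begin{equation*}
 U=\{(z,w)\in\complex^{n-c}\times N \mid |z|^2+r^2<\varepsilon^2\}.
\end{equation*}
Here $N$ is a Euclidean cone over a connected spherical cone-manifold, its regular part is modelled on $\complex^c$ with unitary transition maps, and $r=|w|$ is the distance to the vertex. On $\Uo=U\cap\Mo$ the K\"ahler form is that of the ball,
\begin{equation*}
 \omega=-\ddb\log(1-|Z|^2),\qquad Z=(z,w).
\end{equation*}
The stratum of $x$ is $\{r=0\}$, and the other strata meeting $U$ have smaller codimension. Charts will be shrunk without comment.

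Let $\Sigma_c$ be the union of the strata of complex codimension at least $c$, so that $\Sigma=\Sigma_1$, and put $W=M-\Sigma_2$. At a divisor, $N$ is a plane cone of angle $\theta=2\pi\beta$. The functions $z$ and $t=w^{1/\beta}$ are then holomorphic coordinates, and they make $W$ a complex manifold.

The $\delta$-neighborhood of $\Sigma_c$ has volume $O(\delta^{2c})$. Fix a smooth nondecreasing function $\kappa$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. The functions
\begin{equation*}
 \chi_\delta=1-\kappa\bigl(\log d(\cdot,\Sigma)/\log\delta\bigr)
\end{equation*}
have compact support in $\Mo$, increase to $1$ as $\delta\to0$, and satisfy $\int|\nabla\chi_\delta|^2\to0$. That is, $\Sigma$ has capacity zero.

Up to a bi-Lipschitz change, $M$ is a finite admissible Riemannian polyhedron with $\Sigma$ as a subcomplex. Hence the Sobolev and Poincar\'e inequalities and the estimates of De Giorgi and Moser hold on $M$ \cite[Chapters 5, 6]{EF}. By multiplying test functions by $\chi_\delta$, we see that a function in $W^{1,2}(\Uo)$ which is subharmonic on $\Uo$ is weakly subharmonic on $U$. These estimates therefore give

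\begin{LemNum}\label{Lem:Moser}
Let $U$ be a chart and $v\in W^{1,2}(\Uo)$. If $v$ is nonnegative and subharmonic, then $v\leq C\|v\|_{L^2(U)}$ on a smaller chart. If $v$ is harmonic, then it extends continuously to $U$.
\end{LemNum}

Call a function \emph{tame} if it is continuous on $M$, smooth on $\Mo$, and has bounded first and second covariant derivatives. A smooth function of $z$ and $r^2$ with compact support in a chart is tame, so there are tame partitions of unity.

We shall twice justify an integration by parts against a tame function $\eta$ by the following procedure, which we call \emph{peeling}. We prove the formula for $\eta$ supported in $M-\Sigma_{c+1}$ by induction on $c$. The case $c=0$ is the ordinary Stokes theorem. In the inductive step we may assume that $\eta$ is supported in a chart on a stratum of codimension $c$. We apply the inductive hypothesis to $\eta\chi$, where
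\begin{equation}\label{eq:cutoff}
 \chi=1-\kappa(\log r/\log\delta)\quad\text{if } c=1,\qquad
 \chi=\kappa(r/\delta)\quad\text{if } c\geq2 .
\end{equation}
It then remains to check that the terms containing derivatives of $\chi$ tend to zero with $\delta$.

\subsection{Harmonic maps near $\Sigma$}

Let $\hyp$ be either $\ball$ or the real hyperbolic space of dimension $2n$, and $\vol$ its volume form. Let $\rho$ be a representation of $\Gamma=\pi_1(\Mo)$ in the identity component of the isometry group of $\hyp$. Throughout this section we are given a $\rho$-equivariant Lipschitz map $F:\widetilde{\Mo}\to\hyp$ such that
\begin{equation}\label{eq:volume}
 \int_{\Mo}F^*\vol\neq0 .
\end{equation}

For a chart $U$ at $x$, let $\widetilde U$ be a component of the preimage of $\Uo$. Along each ray of $\widetilde U$ running into $x$, the map $F$ has a limit $p$. Two rays are joined at radius $s$ by a path of length $O(s)$, so $p$ is independent of the ray. Hence $p$ is fixed by the stabilizer of $\widetilde U$, and $d(F,p)$ is bounded on $\widetilde U$.

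The next lemma follows the usual existence proof for equivariant harmonic maps, as in \cite{Labourie}.

\begin{LemNum}\label{Lem:Existence}
There is a $\rho$-equivariant harmonic map $f:\widetilde{\Mo}\to\hyp$ with finite energy on $\Mo$ such that $d(f,F)$ is bounded.
\end{LemNum}

\begin{proof}
Suppose that $\rho(\Gamma)$ fixes a point at infinity. The gradient of a Busemann function at that point is invariant and has nonzero constant divergence. Hence $\vol=d\alpha$ for a bounded invariant form $\alpha$. Then $\int\chi_\delta F^*\vol=-\int d\chi_\delta\wedge F^*\alpha\to0$, contrary to (\ref{eq:volume}). So there is no such fixed point.

Take an energy minimizing sequence $f_j$ of equivariant maps, and put $v_j=d(f_j,F)$. By the Poincar\'e inequality, $v_j-c_j$ is bounded in $L^2(\Mo)$ for some constants $c_j\geq 0$. Fix a small ball in $\widetilde{\Mo}$ and a finite set of generators of $\Gamma$. For each generator $s$, the displacement $d(f_j(x),\rho(s)f_j(x))$ is bounded in $L^2$ of the ball, as we see by integrating $|df_j|$ along a tube of paths from $x$ to $sx$.

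If $c_j$ were unbounded, we could choose points $x_j$ of the ball at which these displacements are bounded while $v_j(x_j)$ is not. Then $f_j(x_j)$ would accumulate at a fixed point at infinity. Therefore $v_j$ is bounded in $L^2$, and a subsequence of $f_j$ converges to a minimizer $f$. It is smooth and harmonic since $\hyp$ is nonpositively curved \cite{SU}.

In a chart, $d(f,p)$ descends to a subharmonic function in $W^{1,2}(\Uo)$. It is bounded by Lemma~\ref{Lem:Moser}, and hence so is $d(f,F)$.
\end{proof}

The derivative of $f$ may well be unbounded near $\Sigma$. What we need is the following. At a divisor, $d_zf$ denotes the derivative with $w$ fixed.

\begin{LemNum}\label{Lem:Errors}
Let $\chi$ be as in {\rm(\ref{eq:cutoff})}. The integral over a chart of each of the following functions tends to zero with $\delta$.
\begin{enumerate}
\item $|\nabla\chi|\,(1+|d_zf|)(1+|df|)+|\partial\bar\partial\chi|\,|d_zf|^2$, \ if $c=1$.
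\item $(|\nabla\chi|+|\partial\bar\partial\chi|)(1+|df|^2)$, \ if $c\geq2$.
\end{enumerate}
\end{LemNum}

\begin{proof}
(1) For $a\in\complex^{n-1}\times\{0\}$, the vector field $X_a=a-\langle Z,a\rangle Z$ is a Killing field of $\ball$. Its flow $\tau_s$ multiplies $w$ by a function of $z$. So for small $s$ it acts on a smaller chart, and lifts so as to commute with the meridian. The distance between two harmonic maps into $\hyp$ is subharmonic. Thus Lemma~\ref{Lem:Moser} applies to $d(f,f\circ\tau_s)$, whose $L^2$ norm is $O(s)$. It follows that $df(X_a)$ is bounded. The $z$-components of the fields $X_a$ span $\complex^{n-1}$, and their $w$-components are $O(r)$. Hence
\begin{equation*}
 |d_zf|\leq C(1+r|df|).
\end{equation*}
Put $L=|\log\delta|$. Since $\log r$ is pluriharmonic, we have $|\nabla\chi|\leq C/(Lr)$ and $|\partial\bar\partial\chi|\leq C/(Lr)^2$. These derivatives are supported in $\{\delta^2\leq r\leq\delta\}$, where $r^{-2}$ has integral $O(L)$. As $df\in L^2$, the Cauchy--Schwarz inequality bounds the integral in (1) by $O(L^{-1/2})$.

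(2) The derivatives of $\chi$ are $O(r^{-2})$ and supported in $\{r\leq2\delta\}$. So it is enough to show that $r^{-2}|df|^2$ is integrable. For a function $G$ of $s=r^2$, the Laplacian is a positive multiple of $(c-s)G'+s(1-s)G''$. For $G=1/(s+\epsilon)$ with $\epsilon>0$, this expression is at most $(2-c-s)G^2\leq0$. Hence for a tame $\eta\geq0$ supported in the chart,
\begin{equation*}
 \Delta(\eta G)\leq 2\nabla\eta\cdot\nabla G+G\Delta\eta\leq Cr^{-3}.
\end{equation*}
The right side is integrable because $2c\geq4$. The function $\psi=d(f,p)^2$ is bounded, lies in $W^{1,2}$, and satisfies $\Delta\psi\geq2|df|^2$. We integrate by parts twice, inserting $\chi_\delta$ and passing to the limit each time, and obtain
\begin{equation*}
 2\int\eta G\,|df|^2\leq-\int\nabla(\eta G)\cdot\nabla\psi=\int\psi\,\Delta(\eta G)\leq C.
\end{equation*}
The constant is independent of $\epsilon$. Now let $\epsilon\to0$.
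\end{proof}

\subsection{The Bochner formula across $\Sigma$}

Extend the metric of $\hyp$ complex bilinearly, and define forms on $\Mo$ by
\begin{equation*}
 \sigma=i\sum_{j,k}\langle\partial_jf,\partial_{\bar k}f\rangle\,dZ_j\wedge d\bar Z_k,\qquad T=\sigma\wedge\omega^{n-2}.
\end{equation*}
We recall a local result on harmonic maps from K\"ahler manifolds. Its last assertion spreads from an open set to all of $\widetilde{\Mo}$ by real analyticity.

\begin{LemNum}[\cite{Siu, Sampson, CT}]\label{Lem:Siu}
We have $\ddb T=Q\,\omega^n$ for a function $Q\geq0$. Suppose that $Q$ vanishes identically and that $df$ has real rank at least three at some point. Then $\hyp=\ball$, and $f$ is holomorphic or antiholomorphic.
\end{LemNum}

We verify the two hypotheses in turn.

\begin{LemNum}\label{Lem:Q}
$Q$ vanishes identically.
\end{LemNum}

\begin{proof}
We show by peeling that $\int\eta\,Q\,\omega^n=\int\ddb\eta\wedge T$ for every tame $\eta\geq0$. On the left we use monotone convergence. On the right, $|T|\leq C|df|^2$ is integrable, and the error is
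\begin{equation*}
 \int\bigl(\eta\,\ddb\chi+i\partial\eta\wedge\bar\partial\chi+i\partial\chi\wedge\bar\partial\eta\bigr)\wedge\sigma\wedge\omega^{n-2}.
\end{equation*}
If $c\geq2$, it tends to zero by Lemma~\ref{Lem:Errors}\,(2). If $c=1$, then $\chi$ depends only on $w$. The first term contains $dw\wedge d\bar w$, and so involves only coefficients of $\sigma$ of size $O(|d_zf|^2)$. The other two contain $dw$ or $d\bar w$, and so involve only coefficients of size $O(|d_zf|\,|df|)$. Thus Lemma~\ref{Lem:Errors}\,(1) applies. The choice $\eta=1$ now gives $\int Q\,\omega^n=0$.
\end{proof}

Let $H_s$, $0\leq s\leq1$, be the geodesic homotopy from $F$ to $f$. For a closed invariant form $\alpha$ on $\hyp$, the form $\gamma_\alpha=\int_0^1\iota_{\partial_s}H^*\alpha\,ds$ descends to $\Mo$, and in the sense of distributions
\begin{equation}\label{eq:homotopy}
 d\gamma_\alpha=f^*\alpha-F^*\alpha .
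\end{equation}
Since $d(f,F)$ is bounded, $\partial_sH$ is bounded and
\begin{equation}\label{eq:dH}
 dH_s=P_s\circ df+P_s'\circ dF
\end{equation}
with uniformly bounded linear maps $P_s$ and $P'_s$.

\begin{LemNum}\label{Lem:Rank}
The rank of $df$ is at least three somewhere.
\end{LemNum}

\begin{proof}
Suppose not, and put $\gamma=\gamma_{\vol}$. Then $f^*\vol=0$. When $\gamma$ is expanded by (\ref{eq:dH}), every term with three factors $df$ vanishes, and hence $|\gamma|\leq C(1+|df|^2)$.

We show by peeling that $\int\eta\,d\gamma=-\int d\eta\wedge\gamma$ for tame $\eta$. The error is $\int\eta\,d\chi\wedge\gamma$. If $c\geq2$, we use Lemma~\ref{Lem:Errors}\,(2). If $c=1$, only the restriction of $\gamma$ to the levels of $r$ occurs. Their tangent spaces are spanned by the $z$-directions and one angular direction. So the integrand is at most $C|\nabla\chi|(1+|d_zf|)(1+|df|)$, and we use Lemma~\ref{Lem:Errors}\,(1). The choice $\eta=1$ gives $\int F^*\vol=0$, contrary to (\ref{eq:volume}).
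\end{proof}

Combining Lemmas \ref{Lem:Existence}, \ref{Lem:Siu}, \ref{Lem:Q} and \ref{Lem:Rank}, we arrive at

\begin{ThNum}\label{Thm:Holomorphic}
Let $M$ be a closed complex hyperbolic cone-manifold of complex dimension $n\geq2$, with arbitrary cone angles. Let $F:\widetilde{\Mo}\to\hyp$ be an equivariant Lipschitz map satisfying {\rm(\ref{eq:volume})}. Then $\hyp=\ball$, and $F$ is at bounded distance from an equivariant map which is holomorphic or antiholomorphic.
\end{ThNum}

\begin{Remark}
In particular, no real hyperbolic cone-manifold has the same type as $M$. Otherwise its developing map would provide such an $F$ with values in real hyperbolic space.
\end{Remark}

\section{Rigidity}

\subsection{Comparison of volume forms}

Suppose that $M$ and $M'$ have the same type by means of $h$, and that the cone angles of $M'$ are less than $2\pi$. We write $\theta=2\pi\beta$ and $\theta'=2\pi\beta'$ for the angles along a divisor $D$ and along $h(D)$. Put
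\begin{equation*}
 \rho=\rho_{M'}\circ h_*,\qquad F=\dev_{M'}\circ\tilde h .
\end{equation*}
Then $\int F^*\vol=\pm\Vol(M')$, and Theorem~\ref{Thm:Holomorphic} provides a map $f$. Replacing $M$ by its complex conjugate if necessary, we assume from now on that $f$ is holomorphic.

In a chart on $D$, the positive meridian is sent by $\rho$ to the rotation through $\theta'$ or $-\theta'$ about a complex hyperplane containing $p$. We do not yet know the sign. Choose coordinates on $\ball$ in which $p=0$ and this hyperplane is $\{Z_n=0\}$.

\begin{LemNum}\label{Lem:Local}
The components $f_1,\dots,f_{n-1}$ are holomorphic functions of $(z,t)$, and $f_n=t^a g(z,t)$ with $g$ holomorphic. Here $a=\beta'$ if the sign is positive, and $a=1-\beta'$ otherwise. In particular $f$ extends to $D$, and maps it holomorphically into the hyperplane.
\end{LemNum}

\begin{proof}
The functions $f_1,\dots,f_{n-1}$ and $t^{-a}f_n$ are single valued for $t\neq0$. They are $O(|t|^{-a})$ with $0<a<1$, so their singularities are removable.
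\end{proof}

The next lemma is a version of the Ahlfors--Schwarz lemma for volume forms.

\begin{LemNum}\label{Lem:Schwarz}
Let $E$ be a closed subset of $\Mo$ whose $(2n-2)$-dimensional Hausdorff measure is zero. Let $\hat\omega$ be a form on $\Mo-E$ which is locally the pull-back of $\omega$ by a holomorphic map to $\ball$. Suppose that $J=\hat\omega^n/\omega^n$ is integrable, and is bounded near each point of $W$. Then $J\leq1$. If $J\equiv1$, then $\hat\omega=\omega$.
\end{LemNum}

\begin{proof}
The form $\omega^n$ is a constant multiple of $(1-|Z|^2)^{-n-1}$ times the Euclidean volume form. Hence, where $J>0$,
\begin{equation}\label{eq:Ricci}
 \ddb\log J=(n+1)(\hat\omega-\omega).
\end{equation}
This proves the last assertion. The trace of $\hat\omega$ with respect to $\omega$ is at least $nJ^{1/n}$, so $\Delta\log J>0$ where $J>1$. Thus $v=\max(\log J,0)$ is subharmonic, and for $\zeta$ with compact support in $\Mo-E$,
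\begin{equation*}
 \int\zeta^2|\nabla v|^2\leq4\int v^2|\nabla\zeta|^2 .
\end{equation*}
Take for $\zeta$ a product of three cutoff functions. The first is $\kappa(d(\cdot,\Sigma_2)/\delta)$. Since $J$ is integrable, $v\in L^6$, and by H\"older's inequality this factor contributes $O(\delta^{-2}\delta^{8/3})$ to the right side. On its support $v$ is bounded. The other two factors remove $\Sigma$ and then $E$. Both sets have capacity zero, so their contributions can be made as small as we please. Therefore $v$ is constant. The constant is zero, since $\Delta v>0$ where $v>0$.
\end{proof}

\subsection{Cone angles less than $2\pi$}

To find the sign in Lemma~\ref{Lem:Local}, we need to know that $f$ and $F$ have the same volume, on $\Mo$ and on every divisor. The proof adapts the arguments of Chern--Levine--Nirenberg and Skoda--El Mir, for which see \cite[Chapter III]{Demailly}.

\begin{LemNum}\label{Lem:Stokes}
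Let $S$ be $\Mo$ or a divisor, and $m$ its complex dimension. Then
\begin{equation*}
 \int_Sf^*\omega^m=\int_SF^*\omega^m .
\end{equation*}
\end{LemNum}

\begin{proof}
Give $S$ the K\"ahler form $\Omega=\omega+f^*\omega$. We claim the following for each point $x$ of the closure $\overline S$.
\begin{quote}
$(*)$ There is a neighborhood $V$ of $x$ such that $S\cap V$ has finite $\Omega$-volume. Moreover there are Lipschitz functions $\chi_j:S\cap V\to[0,1]$ which vanish near $\overline S-S$, tend to $1$ pointwise, and have $\Omega$-Dirichlet integrals tending to zero.
\end{quote}
If $(*)$ holds at every point of a compact set, then it holds for a neighborhood of that set. Indeed we may multiply together functions $1-\eta(1-\chi_j)$, where $\eta$ runs over finitely many bump functions.

The claim implies the lemma. For then $S$ has finite $\Omega$-volume, and the $\chi_j$ can be taken with compact support in $S$. Formulas (\ref{eq:homotopy}) and (\ref{eq:dH}) hold on $S$, and by the latter $\gamma=\gamma_{\omega^m}$ is bounded with respect to $\Omega$. Hence $\int_S\chi_j\,d\gamma=-\int_Sd\chi_j\wedge\gamma\to0$.

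We prove $(*)$ by induction on the codimension of the stratum of $x$. It is trivial for $x\in S$. Let $U$ be a chart at $x\in\overline S-S$, and assume $(*)$ away from $\{r=0\}$. For $0\leq k\leq m-1$, put
\begin{equation*}
 T_k=\Omega^k\wedge\omega^{m-1-k},\qquad
 \mathcal D_k(\zeta)=\int_Si\partial\zeta\wedge\bar\partial\zeta\wedge T_k .
\end{equation*}
Each $\mathcal D_k$ is at most a constant times the $\Omega$-Dirichlet integral.

Use coordinates on $\ball$ centered at $p$. Then $\varphi=-\log(1-|Z|^2)-\log(1-|f|^2)$ is a single valued bounded potential of $\Omega$ on $S\cap U$. Let $\zeta$ be Lipschitz with compact support in $S\cap U$. We integrate $\zeta^2\,\ddb e^\varphi\wedge T_k$ by parts, and use $\ddb e^\varphi=e^\varphi(\Omega+i\partial\varphi\wedge\bar\partial\varphi)$ with the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{eq:mass}
 \int_S\zeta^2\,\Omega\wedge T_k\leq C\,\mathcal D_k(\zeta).
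\end{equation}
In the same way, if $u$ is smooth and $\ddb u\geq i\partial u\wedge\bar\partial u$, then
\begin{equation}\label{eq:energy}
 \int_S\zeta^2\,i\partial u\wedge\bar\partial u\wedge T_k
 \leq4\int_{\operatorname{supp}du}i\partial\zeta\wedge\bar\partial\zeta\wedge T_k .
\end{equation}
By the inductive hypothesis and Fatou's lemma, both inequalities extend to Lipschitz functions $\zeta$ with compact support in $U-\{r=0\}$.

Suppose that $\omega\wedge T_k$ has finite mass on compact subsets of $U$. This is true for $k=0$. Let $\psi_j<0$ be a smooth convex nondecreasing function of $\log r^2$, which equals $\log r^2$ where $\log r^2\geq-j$ and is constant near $r=0$. It is plurisubharmonic, so (\ref{eq:energy}) applies to $u_j=-\log(-\psi_j)$. Since $du_j$ vanishes near $r=0$, we may there take any Lipschitz $\zeta$ with compact support in $U$. Letting $j\to\infty$, we find that
\begin{equation*}
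 u=-\log(-\log r^2)
\end{equation*}
has finite $\mathcal D_k$-energy on compact subsets of $U$.

The functions $\lambda_j=1-\kappa(-u/j)$ vanish near $r=0$ and tend to $1$. By what we have just seen, their $\mathcal D_k$-energies on compact subsets of $U$ tend to zero. Now apply (\ref{eq:mass}) to $\lambda_j$ times a fixed bump function. It shows that $\Omega\wedge T_k$ has finite mass on compact subsets of $U$.

Since $\Omega\wedge T_k=\omega\wedge T_{k+1}$ for $k<m-1$, we can repeat this up to $k=m-1$. There it gives finite $\Omega$-volume, and shows that the $\Omega$-Dirichlet integral of $\lambda_j$ near $x$ tends to zero. Finally we multiply $\lambda_j$ by a cutoff function which the inductive hypothesis provides on its support. This proves $(*)$ at $x$.
\end{proof}

\begin{ThNum}\label{Thm:Holonomy}
Let $M$ and $M'$ be closed complex hyperbolic cone-manifolds of complex dimension $n\geq2$, having the same type by means of $h$. Suppose that $\theta\leq\theta'<2\pi$ along every divisor. Then
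\begin{equation*}
 \Vol(M')\leq\Vol(M).
\end{equation*}
Equality holds if and only if $\theta=\theta'$ along every divisor. In that case $\rho_{M'}\circ h_*$ is conjugate to $\rho_M$ by a holomorphic or antiholomorphic isometry of $\ball$.
\end{ThNum}

\begin{proof}
Let $S$ be $\Mo$ or a divisor. The right side in Lemma~\ref{Lem:Stokes} is $\pm m!\Vol(h(S))$, according as $h|_S$ preserves or reverses the complex orientation. The left side is nonnegative. So $h$ preserves the orientation of $W$ and of every divisor, and therefore takes positive meridians to positive meridians. Thus $a=\beta'$ in Lemma~\ref{Lem:Local}.

Put $\hat\omega=f^*\omega$ and $J=\hat\omega^n/\omega^n$. By Lemma~\ref{Lem:Stokes}, the integral of $J$ over $M$ is $\Vol(M')$. The Jacobian of $f$ with respect to $(z,t)$ is $O(|t|^{\beta'-1})$, while $dw/dt=\beta t^{\beta-1}$. Hence near a divisor
\begin{equation}\label{eq:order}
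 J=O\bigl(|t|^{2(\beta'-\beta)}\bigr),
\end{equation}
which is bounded. Lemma~\ref{Lem:Schwarz} gives $J\leq1$, and the inequality follows.

Suppose that the volumes are equal. Then $J\equiv1$, and (\ref{eq:order}) forces $\beta=\beta'$. Also $f^*\omega=\omega$, so $f$ is a developing map of $M$. Since $f$ is equivariant for $\rho_{M'}\circ h_*$, the holonomies are conjugate. The conjugating isometry is antiholomorphic exactly when we replaced $M$ by its conjugate. Conversely, if the angles are equal, we may exchange $M$ and $M'$ in the inequality.
\end{proof}

\subsection{Cone structures on a ball quotient}

Let $\Lambda$ be a cocompact lattice in $\PU(n,1)$. The orbifold $O=\Lambda\backslash\ball$ is a normal complex space. It is also a cone-manifold whose angles have the form $2\pi/k$ with $k\geq2$. Let $M$ have the type of $O$ by means of $h:M\to O$. We now make no assumption on the cone angles of $M$.

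We take $M'=O$ in \S3.1. The holomorphic map $f$ descends to a map $\phi:\Mo\to O$.

\begin{LemNum}\label{Lem:Extension}
The map $\phi$ extends to a continuous map $M\to O$ homotopic to $h$. It is holomorphic on $W$ and on each stratum, and it sends each divisor $D$ into the closure of $h(D)$.
\end{LemNum}

\begin{proof}
Let $U$ be a chart at $x$. The stabilizer of $\widetilde U$ is sent by $\rho$ into the finite group $\Lambda_p$ which fixes $p$. Embed $\Lambda_p\backslash\ball$ in some $\complex^q$ by invariant polynomials. Composing them with $f$, we get bounded holomorphic functions of finite energy on $\Uo$. They extend holomorphically to $U\cap W$ by Riemann's theorem, and continuously to $U$ by Lemma~\ref{Lem:Moser}. Their restrictions to $\{r=0\}$ are locally uniform limits of their restrictions to $\{w=sw_0\}$ as $s\to0$, and so are holomorphic.

The parts of $\widetilde U$ over smaller charts are connected, and $\Lambda_p$ is finite. So $f$ itself has a limit on $\widetilde U$ as the base point tends to $x$. The same is true of $F$. Hence the geodesic homotopy descends and extends to a homotopy from $h$ to $\phi$. The last assertion follows from Lemma~\ref{Lem:Local}.
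\end{proof}

Call a subset of a complex space \emph{thin} if it lies in a countable union of holomorphic images of manifolds of complex dimension at most $n-2$. Its topological dimension is at most $2n-4$, and so is its Hausdorff dimension in holomorphic coordinates.

\begin{LemNum}\label{Lem:Biholomorphic}
There is a thin compact set $K\subset O$ containing $\Sigma_2(O)$ with the following properties. The set $A=\phi^{-1}(K)$ contains $\Sigma_2$, and $A\cap W$ is thin. The map $\phi:M-A\to O-K$ is biholomorphic, and carries $D-A$ onto $h(D)-K$ for each divisor $D$.
\end{LemNum}

\begin{proof}
Let $R$ be the set of points of $W$ which are critical for $\phi$ or are sent into $\Sigma_2(O)$. It is a closed analytic subset of $W$. It is proper, since $\int f^*\omega^n\neq0$ by Lemma~\ref{Lem:Stokes}. Put
\begin{equation*}
 K=\Sigma_2(O)\cup\phi(R\cup\Sigma_2).
\end{equation*}
This is a compact set of measure zero. Over its complement, $\phi$ is proper and locally biholomorphic. Its degree is $\pm1$ because it is homotopic to $h$, and all local degrees are $+1$. Hence $\phi:M-A\to O-K$ is biholomorphic.

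Suppose that $\phi$ has rank $n-1$ on some component of $R$. Near a generic point of that component, $\phi$ is a map between complex manifolds of the form $(y_1,\dots,y_n)\mapsto(y_1,\dots,y_{n-1},y_n^e)$ with $e\geq2$. This is impossible, since almost every point has only one preimage. So $\phi(R)$ is thin, and by Lemma~\ref{Lem:Extension} so is $K$.

We next show that $R$ has no component of dimension $n-1$. We use \v{C}ech cohomology with rational coefficients. The map $\phi$ induces isomorphisms $H^*(O)\to H^*(M)$ and $H^*(O,K)\to H^*(M,A)$. By the five lemma,
\begin{equation*}
 H^{2n-2}(A)\cong H^{2n-2}(K)=0 .
\end{equation*}
The set $A'=R\cup\Sigma_2$ is closed in $A$. The difference $A-A'$ is thin, since $\phi$ is locally biholomorphic there. Thus $A$ has dimension at most $2n-2$, so that $H^{2n-1}(A,A')=0$, and therefore $H^{2n-2}(A')=0$.

Let $Y$ be the set of points at which $R$ is smooth of complex dimension $n-1$. It is an oriented manifold which is open in $A'$, and $A'-Y$ has dimension at most $2n-4$. Hence $H^{2n-2}_c(Y)\cong H^{2n-2}(A')=0$, which means that $Y$ is empty. Consequently $R$ and $A\cap W$ are thin.

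Finally, $\phi$ maps $D-A$ into $h(D)-K$. The image is nonempty, open and closed, and $h(D)-K$ is connected because $K$ is thin.
\end{proof}

\begin{ThNum}\label{Thm:Isometry}
Let $O$ be a compact ball quotient orbifold of complex dimension $n\geq2$. Let $M$ and $M'$ be complex hyperbolic cone-manifolds having the type of $O$ by means of $h$ and $h'$. Suppose that corresponding divisors of $M$ and $M'$ have equal cone angles, of any size. Then $h'^{-1}\circ h$ is homotopic to a holomorphic or antiholomorphic isometry $M\to M'$.
\end{ThNum}

\begin{proof}
After conjugating $M$ or $M'$ if necessary, we obtain maps $\phi$ and $\phi'$ as in Lemma~\ref{Lem:Biholomorphic}. Replacing the two thin sets by their union, we may use the same $K$ for both. Then
\begin{equation*}
 \Phi=\phi'^{-1}\circ\phi:M-\phi^{-1}(K)\to M'-\phi'^{-1}(K)
\end{equation*}
is biholomorphic, and it matches corresponding divisors. Put $A=\phi^{-1}(K)$ and $E=A\cap\Mo$. Let $\hat\omega$ be the pull-back by $\Phi$ of the K\"ahler form of $M'$, and put $J=\hat\omega^n/\omega^n$. The integral of $J$ is $\Vol(M')$.

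Near a point of a divisor outside $A$, both volume forms are comparable to $|t|^{2\beta-2}$ times a smooth one. So $J$ is bounded near each point of $W-A$. In a chart at a point of $A\cap W$, consider the function
\begin{equation*}
 \log J-(n+1)\log(1-|Z|^2).
\end{equation*}
By (\ref{eq:Ricci}) it is plurisubharmonic off $A\cup\Sigma$. It is therefore plurisubharmonic off $A$, being locally bounded above there. A plurisubharmonic function extends across a closed set whose $(2n-2)$-dimensional Hausdorff measure is zero \cite{Shiffman}. Hence $J$ is bounded near the points of $A\cap W$ also.

Lemma~\ref{Lem:Schwarz} now gives $J\leq1$. Exchanging $M$ and $M'$ gives $J\geq1$, and thus $\hat\omega=\omega$. The set $E$ is too small to affect lengths of paths, so $M$ is the metric completion of $\Mo-E$. The same holds for $M'$. Therefore $\Phi$ extends to an isometry $M\to M'$. By continuity $\phi'\circ\Phi=\phi$, and so $\Phi$ is homotopic to $h'^{-1}\circ h$.
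\end{proof}

\begin{Remark}
Thurston's space of five points with equal weights has cone angles $2\pi/5$ and is a compact ball quotient $O$ \cite{DM, Thurston}. Its real locus is the surface $\overline{X_5}$ of \cite{KNY}. Let $\theta_1,\dots,\theta_5$ be positive weights with sum $2\pi$ and $\theta_i+\theta_j<\pi$ for $i\neq j$. They define a cone structure along the same ten normally crossing curves, with angles $2\pi-2\theta_i-2\theta_j$. A radial rescaling normal to the curves shows that it has the type of $O$. By Theorem~\ref{Thm:Isometry}, it is the only complex hyperbolic cone-manifold with this type and these angles.
\end{Remark}

\begin{Remark}
Theorem~\ref{Thm:Holonomy} applies to all compact spaces of weighted points, in every dimension $n\geq2$. We do not know whether its conclusion can always be improved to an isometry. Nor does the proof reach real hyperbolic cone-manifolds. There the normal component of a harmonic map may behave like $\bar w^{(2\pi-\theta)/\theta}$, whose derivative is unbounded exactly when $\theta>\pi$. In the complex case this term is excluded by Theorem~\ref{Thm:Holomorphic} and Lemma~\ref{Lem:Stokes}.
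\end{Remark}

\end{document}
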